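\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{assumption}{Assumption}

\title{Null Controllability of the Heat Equation in Planar Media with Rough Boundaries and Measurable Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical proofs of null controllability for the heat equation require a regular boundary and Lipschitz coefficients. We prove that in two space dimensions the heat equation of any measurable, uniformly elliptic Riemannian metric is null controllable, in any time and from any set of positive measure. The boundary condition is of Dirichlet or Neumann type, and the domain can be Lipschitz, cracked or fractal. A conformal transformation moves all the roughness into a Jacobian, which acts as a singular potential in a coupled elliptic system. For such systems we obtain a unique continuation estimate whose exponent is sublinear in the $L^s$ norm of the potential, for every $s>1$ and uniformly in the number of equations. The cost of the control in time $T$ is at most $\exp(CT^{-\beta})$ for some $\beta$, and we show that no single $\beta$ works for all measurable metrics.
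\end{abstract}

\section*{Introduction}

A heat conductor is null controllable if any initial temperature can be brought exactly to zero, in a prescribed time, by sources placed in a small part of the body. This property measures how well the whole temperature field can be recovered from local observations, and it is therefore basic in inverse problems as well as in control theory. Real conductors are often irregular. A polycrystal has principal axes that jump from grain to grain, and the surface of a body can be corrugated at every scale. Whether controllability survives such irregularities is a long-standing question; see \cite{fcz,zuazua} for the case of rough coefficients.

For smooth media, null controllability is due to Lebeau and Robbiano \cite{lr} and to Fursikov and Imanuvilov \cite{fi}. Burq and Moyano \cite{bm} treat Lipschitz coefficients, $W^{2,\infty}$ boundaries and measurable control sets. The Dirichlet Laplacian in locally star-shaped Lipschitz domains is treated in \cite{aewz}, and coefficients that jump across smooth interfaces in \cite{dop,lrr}. In one dimension, bounded measurable coefficients are allowed by a theorem of Alessandrini and Escauriaza \cite{ae}. In three dimensions, a H\"older continuous conductivity can have a compactly supported eigenfunction \cite{filonov}, and controllability then fails. In two dimensions the argument of \cite{ae} does not apply, because it adds a variable and would lead to a three-dimensional elliptic equation. In this paper we settle the two-dimensional problem for measurable Riemannian metrics, and more generally for measurable conductivities whose determinant belongs to $W^{1,q}$ with $q>2$, in a class of domains that contains the Lipschitz domains and the von Koch snowflake (Theorem \ref{main}). To our knowledge the result is new for measurable metrics in a disc, for the Neumann Laplacian in a general Lipschitz domain, and for both Laplacians in the snowflake.

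The starting point is the device used by Gomez \cite{gomez} for acoustic waveguides with a rough surface. A conformal map flattens the boundary, and the roughness survives only in a Jacobian that multiplies the spectral parameter and couples the modes. We use the quasiconformal version of this map, followed by a reflection, as Shargorodsky and Sobolev \cite{ss} do for periodic waveguides. The roughness is not small here, and we only know that the Jacobian is in $L^s$ for some $s>1$. The main work is a unique continuation estimate for systems with such potentials (Theorem \ref{ucp}).

Section \ref{s1} contains the model and the main result. Section \ref{s2} describes the conformal transformation. In Section \ref{s3} we derive the coupled system and state the three steps of the unique continuation estimate. In Section \ref{s4} we return to the heat equation. The proofs are collected in the Appendix.

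\section{Conduction Model and Main Result}\label{s1}

Let $\Omega\subset\R^2$ be a bounded connected open set and let $\omega\subset\Omega$ be a measurable set of positive measure. We consider
\begin{equation}\label{heat}
c(x)\,\partial_t y-\dv(A(x)\nabla y)=c(x)\1_\omega(x)F(t,x)\quad\text{in }(0,T)\times\Omega,\qquad y(0)=y_0,
\end{equation}
where $y$ is the temperature, $c$ the heat capacity, $A$ the conductivity and $F$ the control. All these quantities are real.

The roughness of the boundary is described by the quasihyperbolic distance $k_\Omega(x,x')$. This is the infimum of $\int\dist(\cdot,\partial\Omega)^{-1}d\ell$ over the curves that join $x$ to $x'$ in $\Omega$.

\begin{assumption}\label{a1}
The boundary of $\Omega$ has finitely many components, and none of them is a point. For some $x_0\in\Omega$ and $C>0$,
\[k_\Omega(x_0,x)\le C\big(1+|\log\dist(x,\partial\Omega)|\big)\qquad\text{for all }x\in\Omega .\]
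\end{assumption}

This inequality holds in every John domain. In particular it holds in Lipschitz domains, in quasidiscs such as the snowflake, and in a disc with a straight crack.

\begin{assumption}\label{a2}
The function $c$ and the symmetric matrix $A$ are measurable, with $C^{-1}\le c\le C$ and $C^{-1}I\le A\le CI$. Moreover $\det A\in W^{1,q}(\Omega)$ for some $q>2$.
\end{assumption}

No regularity is asked of the heat capacity, of the principal axes of $A$, or of the ratio of its eigenvalues. The heat equation $\partial_ty=\Delta_{\mathsf g}y$ of a Riemannian metric $\mathsf g$ corresponds to $c=\sqrt{\det\mathsf g}$ and $A=c\,\mathsf g^{-1}$, so that $\det A=1$. Assumption \ref{a2} therefore holds for \emph{every} measurable metric with $C^{-1}I\le\mathsf g\le CI$. It also holds for every uniformly elliptic Lipschitz conductivity.

We write $\|\cdot\|$ and $\|\cdot\|_\omega$ for the norms of $L^2(\Omega,c\,dx)$ and $L^2(\omega,c\,dx)$. Let $L\ge0$ be the self-adjoint operator in $L^2(\Omega,c\,dx)$ defined by the form $\int_\Omega A\nabla y\cdot\nabla y$. The form domain is $H^1_0(\Omega)$ for the Dirichlet condition and $H^1(\Omega)$ for the Neumann condition. Equation \eqref{heat} means $y'+Ly=\1_\omega F$. Let $K(T)\in[0,+\infty]$ be the best constant in the observability inequality
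\begin{equation}\label{obs}
\|e^{-TL}y_0\|^2\le K(T)^2\int_0^T\|e^{-tL}y_0\|_\omega^2\,dt,\qquad y_0\in L^2(\Omega).
\end{equation}
By the usual duality \cite{zuazua}, if $K(T)<\infty$ then for every $y_0$ there is a control with $\int_0^T\|F\|_\omega^2dt\le K(T)^2\|y_0\|^2$ such that $y(T)=0$.

\begin{thm}\label{main}
Under Assumptions \ref{a1} and \ref{a2}, and for either boundary condition, there is $\beta<\infty$ with the following property. For every measurable set $\omega\subset\Omega$ of positive measure there is $C$ such that
\[K(T)\le\exp(CT^{-\beta}),\qquad 0<T\le1 .\]
In particular, \eqref{heat} is null controllable from $\omega$ in every time $T>0$.
\end{thm}

Some assumption on the boundary is necessary. Attach to a square a sequence of shrinking rooms through sufficiently thin passages. There are then functions of norm one, supported outside the square, whose energy tends to zero. The Neumann semigroup almost fixes them, so \eqref{obs} fails when $\omega$ lies in the square.

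For smooth media one can take $\beta=1$. The next theorem shows that this is lost for measurable metrics, and that $\beta$ must be allowed to depend on the medium.

\begin{thm}\label{lower}
For every $\beta>1$ there are a smooth bounded simply connected domain $\Omega$, coefficients satisfying Assumption \ref{a2} with $\det A=1$, a nonempty open set $\omega\subset\Omega$ and $C>0$ such that, for either boundary condition and all small $T$,
\[K(T)\ge\exp(C^{-1}T^{-\beta}).\]
\end{thm}

\section{Conformal Transformation of the Domain}\label{s2}

We flatten the boundary with a map that is conformal for the metric $A^{-1}$. A \emph{circle domain} will mean an open disc from which finitely many disjoint closed discs of positive radius, contained in it, have been removed.

\begin{prop}\label{map}
There are a circle domain $D$, a quasiconformal homeomorphism $\Phi:D\to\Omega$ and $s\in(1,2)$ such that
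\[J=\det D\Phi\in L^s(D)\qquad\text{and}\qquad\kappa=\sqrt{\det A}\circ\Phi\in W^{1,2s}(D).\]
The map $y\mapsto\tilde y=y\circ\Phi$ is an isomorphism from $H^1(\Omega)$ onto $H^1(D)$ and from $H^1_0(\Omega)$ onto $H^1_0(D)$, and
\begin{equation}\label{forms}
\int_\Omega A\nabla y\cdot\nabla y=\int_D\kappa|\nabla\tilde y|^2,\qquad\int_\Omega cy^2=\int_D(c\circ\Phi)J\,\tilde y^2 .
\end{equation}
The operator $L$ has compact resolvent.
\end{prop}

Let $(e_j)$ be an orthonormal basis of real eigenfunctions of $L$, with eigenvalues $\lambda_j$. Since the boundary of $D$ consists of circles, it can be removed by reflection. Let $X$ be the Schottky double of $D$, that is, the closed Riemann surface obtained by gluing $D$ to its mirror image. We fix a smooth conformal metric on $X$ which is invariant under the reflection. Gradients, distances and Lebesgue norms $\|\cdot\|_t$ on $X$ refer to this metric. Let $\rho$ be the density of $(c\circ\Phi)J\,dx$ with respect to its area measure. We extend $\rho$ and $\kappa$ evenly to $X$. We extend $\tilde e_j$ evenly in the Neumann case and oddly in the Dirichlet case.

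\begin{prop}\label{double}
We have $\rho\in L^s(X)$, $\dd:=\nabla\log\kappa\in L^{2s}(X)$, $\tilde e_j\in W^{2,s}(X)$, and
\begin{equation}\label{eig}
\Delta\tilde e_j+\dd\cdot\nabla\tilde e_j=-\lambda_j\frac\rho\kappa\,\tilde e_j\quad\text{on }X .
\end{equation}
\end{prop}

Both propositions are proved in Section \ref{pmap}. The principal part of \eqref{eig} is smooth. The price is that $\rho$ is in general unbounded, and that $s$ can be arbitrarily close to $1$.

\section{Mode Coupling and Unique Continuation}\label{s3}

\subsection{Coupled Equations}

For $\lambda\ge1$ let $E_\lambda$ be the span of the $e_j$ with $\lambda_j\le\lambda$. The usual way to study $\phi\in E_\lambda$ is to extend it harmonically in an additional variable. This would put $\rho$ back into the principal part. We stay in two dimensions and consider the sequence
\begin{equation}\label{seq}
\phi_n=(L/2\lambda)^n\phi,\quad n\ge0,\qquad\text{for which}\qquad\|\phi_n\|\le2^{-n}\|\phi\| .
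\end{equation}
The function $U=(\tilde\phi_n)_{n\ge0}$ takes its values in the finite-dimensional subspace of $\ell^2$ spanned by the sequences $((\lambda_j/2\lambda)^n)_n$ with $\lambda_j\le\lambda$. By \eqref{eig}, each component is coupled to the next one:
\begin{equation}\label{coupled}
\Delta\tilde\phi_n+\dd\cdot\nabla\tilde\phi_n=-2\lambda\frac\rho\kappa\,\tilde\phi_{n+1},\qquad\text{so that}\qquad|\Delta U+\dd\cdot\nabla U|\le2\lambda\frac\rho\kappa\,|U| .
\end{equation}

\begin{thm}\label{ucp}
Let $X$ be a closed connected oriented smooth Riemannian surface and let $s\in(1,2)$. There is $\sigma\in(1/2,1)$ such that for every vector field $\dd\in L^{2s}(X)$ and every $\epsilon>0$ there is a constant $C$ with the following property. Let $N\ge1$, $M\ge1$, and let $V\ge0$ satisfy $\|V\|_s\le M$. If $U\in W^{2,s}(X;\R^N)$ satisfies
\[|\Delta U+\dd\cdot\nabla U|\le V|U|\quad\text{a.e.},\]
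then $|U|\ge e^{-CM^\sigma}\max_X|U|$ outside a set of area at most $\epsilon$.
\end{thm}

The constants do not depend on $N$. The inequality $\sigma<1$ is what the control problem requires, since the loss $e^{C\lambda^\sigma}$ has to be beaten by the dissipation $e^{-\lambda T}$. For bounded potentials, Carleman estimates give the exponent $2/3$, which is the one in Meshkov's example \cite{meshkov}. The Carleman bounds that we know for $L^s$ potentials \cite{dz} do not give an exponent below $1$ when $s\le2$. The planar methods of \cite{ksw,lmnn} concern one real equation and do not apply to \eqref{coupled}.

The proof has three steps. In the rest of this section we work in the setting of Theorem \ref{ucp} and put $p=(1+s)/2$.

\subsection{Separation of Scales}

The first step removes the variations of the potential that occur well below the local wavelength.

\begin{prop}\label{mult}
Let $\eta\in(0,1)$. For $M$ large enough there are $u\in W^{2,2p}(X;\R^N)$, a Lipschitz function $\gamma\ge1$ and a function $b\ge0$ such that $\frac12|u|\le|U|\le2|u|$ and
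\begin{gather}
|\Delta u|\le b\,(|\nabla u|+\gamma|u|),\qquad|\nabla\gamma|\le\gamma^2,\label{red}\\
\|b\|_{2p}^2\le CM^{1-\eta},\qquad\|\gamma\|_{2p}^2\le CM^{1+\eta}.\label{sizes}
\end{gather}
The constant $C$ and the threshold for $M$ depend only on $X$, $s$, $\dd$ and $\eta$.
\end{prop}

The length $1/\gamma$ is a variant of Shen's critical radius \cite{shen}. The function $u$ is obtained by dividing $U$ by an approximate matrix solution, in analogy with the positive multipliers of \cite{ksw}. We have gained a power of $M$ in $b$ and lost one in $\gamma$.

\subsection{The Logarithmic Amplitude}

The second step shows that the large coefficient $\gamma$ does harm only where the amplitude of $u$ varies slowly.

\begin{prop}\label{logamp}
Let $u\in W^{2,2p}(X;\R^N)$ vanish nowhere and satisfy \eqref{red}, where $\gamma\ge1$ is Lipschitz and $0\le b\in L^{2p}$. There are $h\in W^{1,2p}(X)$ and a vector field $Y$ such that $|h-\log(\gamma|u|+|\nabla u|)|\le2$ and, in the sense of distributions,
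\begin{equation}\label{ineq}
\dv(\nabla h-Y)\ge-f-g^2\,\1_{\{|\nabla h|\le g\}},\qquad|Y|\le g .
\end{equation}
Here $f=C(1+b^2)$ and $g=C(\gamma+b)$, with $C$ depending only on $X$.
\end{prop}

Elliptic inequalities that hold only where the gradient is large were studied by Imbert and Silvestre \cite{is}, with a constant threshold. Here the threshold $g$ is unbounded and $f$ is barely integrable. The third step is an estimate adapted to this situation.

\begin{prop}\label{pot}
There is $\eta\in(0,1/9)$, depending only on $X$ and $p$, with the following property. Let $h\in W^{1,2p}(X)$ satisfy \eqref{ineq} with functions $f,g\ge0$ such that
\[\|f\|_p\le C_0M^{1-\eta},\qquad\|g\|_{2p}^2\le C_0M^{1+\eta}.\]
Then, for $M$ large enough,
\[\int_X(\max_Xh-h)\le CM^{1-\eta/2}.\]
The constant $C$ and the threshold for $M$ depend only on $X$, $p$ and $C_0$.
\end{prop}

Without the indicator function in \eqref{ineq} one would only get $M^{1+\eta}$. The improvement comes from an obstacle problem, together with a quantitative form of the fact that $\Delta v=0$ almost everywhere on $\{\nabla v=0\}$. The three propositions and Theorem \ref{ucp} are proved in Sections \ref{pmult}--\ref{pucp}.

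\section{Observation of the Low Modes}\label{s4}

We return to the domain $\Omega$. Let $\sigma$ be the exponent of Theorem \ref{ucp} for the surface $X$ and the number $s$ of Section \ref{s2}. Up to constant factors, the functions $\phi_n$ are the time derivatives of $e^{tL}\phi$ at $t=0$. They can therefore be estimated on $\omega$ from an observation over a short time interval, whatever the regularity of the coefficients in $\omega$.

\begin{prop}\label{low}
There is $C_*>0$ such that for all $\lambda\ge1$, $\phi\in E_\lambda$ and $\tau\ge C_*\lambda^{\sigma-1}$,
\[\|\phi\|^2\le e^{C_*\lambda^\sigma}\int_0^\tau\|e^{tL}\phi\|_\omega^2\,dt .\]
\end{prop}

Theorem \ref{main} follows, with $\beta=\sigma/(1-\sigma)$, by the Lebeau--Robbiano method in the telescoping form due to Miller \cite{miller}. When only the boundary is rough, the time integral can be dispensed with and we obtain a spectral inequality of the classical form.

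\begin{prop}\label{spec}
Suppose that Assumption \ref{a1} holds, that $A=I$ and that $c=1$. There is $C$ such that for all $\lambda\ge2$ and $\phi\in E_\lambda$,
\[\|\phi\|\le e^{C\lambda^\sigma\log\lambda}\|\phi\|_\omega .\]
\end{prop}

\section*{Conclusion}

In two dimensions, the heat equation of a measurable metric is null controllable in every finitely connected domain that satisfies Assumption \ref{a1}. Roughness does not create a minimal control time, but it can raise the cost of fast controls from $\exp(C/T)$ to $\exp(CT^{-\beta})$ with $\beta$ arbitrarily large. Two questions are not answered here. We have not determined the best $\beta$ for a given medium. We also do not treat conductivities whose determinant is merely measurable, such as general isotropic ones, because a conformal transformation does not remove the factor $\kappa$ in \eqref{forms}.

\section{Appendix}

The letter $C$ denotes positive constants that may change from line to line. They never depend on $N$, $M$, $\lambda$ or $T$.

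\subsection{Proof of Propositions \ref{map} and \ref{double}}\label{pmap}

We use the following known facts.
\begin{enumerate}
\item Quasiconformal maps preserve null sets and $W^{1,2}_{\rm loc}$, and they obey the chain rule and the change of variables formula \cite{aim}.
\item The Jacobian of a quasiconformal map satisfies a reverse H\"older inequality \cite{aim}. For $t>1$ close to $1$ and every square $Q$ such that $4Q$ lies in the domain, $\int_QJ^t\le C|Q|^{1-t}(\int_{2Q}J)^t$.
\item If $\Phi:D\to\Omega$ is quasiconformal, then $k_D(z,z')\le C(1+k_\Omega(\Phi z,\Phi z'))$ \cite{go}.
\item Under Assumption \ref{a1}, $\int_\Omega e^{\epsilon k_\Omega(x_0,x)}dx<\infty$ for some $\epsilon>0$ \cite{smst}.
\end{enumerate}

Extend $\hat A=A/\sqrt{\det A}$ by the identity outside $\Omega$. The measurable Riemann mapping theorem \cite{aim} gives a quasiconformal map $G$ of the plane with $DG^TDG=(\det DG)\hat A^{-1}$. By Koebe's theorem on finitely connected domains, there is a conformal map from a circle domain $D$ onto $G(\Omega)$. No circle degenerates, since no boundary component of $G(\Omega)$ is a point. Composing with $G^{-1}$ we obtain $\Phi$, with $D\Phi\,D\Phi^T=J\,\hat A\circ\Phi$. This identity gives \eqref{forms}.

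The higher integrability of $J$ is a result of Astala and Koskela \cite{ak}; we recall the argument. Let $z_0=\Phi^{-1}(x_0)$. Sum the inequality of item 2 over the Whitney squares of $D$, using $\int_{2Q}J\le|\Omega|$. Since $-\log\dist(z,\partial D)\le k_D(z_0,z)+C$, items 3 and 4 give
\[\int_DJ^t\le C\int_D\dist(z,\partial D)^{-2(t-1)}J\le C\int_\Omega e^{C(t-1)k_\Omega(x_0,x)}dx<\infty\]
for some $t>1$. Next, let $w=|\nabla\sqrt{\det A}|\in L^q(\Omega)$. We have $|\nabla\kappa|\le C(w\circ\Phi)J^{1/2}$. For $1<s<q/2$, H\"older's inequality gives
\[\int_D|\nabla\kappa|^{2s}\le C\Big(\int_\Omega w^q\Big)^{2s/q}\Big(\int_DJ^{s(q-2)/(q-2s)}\Big)^{1-2s/q}.\]
We choose $s\in(1,2)$ so close to $1$ that $s(q-2)/(q-2s)\le t$. Then also $s\le t$.

Since $J\in L^s$, the space $H^1(D)$ is compactly embedded in $L^2(D,J\,dx)$. Conversely, let $y\in H^1(\Omega)$. Then $\nabla\tilde y\in L^2(D)$, so $\tilde y\in H^1(D)$ because $D$ is smooth. By the Poincar\'e inequality, $\tilde y$ differs from its mean by a function whose $H^1(D)$ norm is at most $C\|\nabla\tilde y\|_{L^2}$. The mean is then controlled by the norm of $\tilde y$ in $L^2(J\,dx)$ and by the same quantity. This proves the isomorphism of the $H^1$ spaces and the compactness of the resolvent. Compact supports are preserved, so the $H^1_0$ spaces correspond as well. Proposition \ref{map} is proved.

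The Dirichlet integral is conformally invariant. Hence $\int_D\kappa\nabla\tilde e_j\cdot\nabla\psi=\lambda_j\int_D\rho\,\tilde e_j\psi$ in the metric of $X$, for every $\psi$ in the form domain. The extension of $\tilde e_j$ is in $H^1(X)$, and that of $\kappa$ is in $W^{1,2s}(X)$. Split a test function on $X$ into its even and odd parts. The part with the parity of $\tilde e_j$ restricts to an element of the form domain, and the other part contributes zero to both sides. This gives \eqref{eig} in the sense of distributions.

Finally, $\tilde e_j$ lies in every $L^t$ with $t<\infty$, so \eqref{eig} shows that $\Delta\tilde e_j\in L^{2s/(s+1)}$. Therefore $\tilde e_j$ is bounded and $\nabla\tilde e_j\in L^{2s}$. A second use of \eqref{eig} gives $\tilde e_j\in W^{2,s}$. \qed

\subsection{Proof of Proposition \ref{mult}}\label{pmult}

Put $P=\Delta+\dd\cdot\nabla$ and $\delta=M^{-\eta}$. Matrices are measured in the operator norm. We have $PU=\mathcal VU$ with $|\mathcal V|\le V$, where $\mathcal V=(PU)U^T/|U|^2$ on $\{U\ne0\}$ and $\mathcal V=0$ elsewhere. Replacing $V$ by $V+M$, we may assume that $V\ge M$ and $\|V\|_s\le CM$.

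\paragraph{The local scale.} Let $r(x)>0$ be the unique solution of
\begin{equation}\label{radius}
r^{2p-2}\int_{B(x,r)}V^p=\delta^p .
\end{equation}
Since $V\ge M$, we have $r\le CM^{-1/2}$. The ball $B(x',r(x)+\dist(x,x'))$ contains $B(x,r(x))$, so $r$ is $1$-Lipschitz. For large $M$, the function $\gamma=1/r$ is thus Lipschitz, with $\gamma\ge1$ and $|\nabla\gamma|\le\gamma^2$. By \eqref{radius}, $\gamma^{2p}$ is at most $C\delta^{-p}$ times the Hardy--Littlewood maximal function of $V^p\in L^{s/p}$. As $s/p>1$, this gives $\|\gamma\|_{2p}^2\le CM/\delta$.

Take a maximal family of disjoint balls $B(x_j,r_j/20)$, where $r_j=r(x_j)$. The balls $B(x_j,r_j/8)$ cover $X$. On $B_j=B(x_j,r_j/4)$ we have $\frac34r_j\le r\le\frac54r_j$, so the $B_j$ have bounded overlap. Let $(\zeta_j)$ be a smooth partition of unity with $\zeta_j\in C_c^\infty(B_j)$ and $|\nabla^k\zeta_j|\le Cr_j^{-k}$ for $k\le2$.

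\paragraph{Local matrix solutions.} On $B_j$ use an isothermal coordinate from a fixed finite atlas. Let $\mathcal G_j$ be the integral operator on $B_j$ with kernel $(2\pi)^{-1}\log(|z-z'|/r_j)$ with respect to the area measure, so that $\Delta\mathcal G_j$ is the identity. For matrix functions on $B_j$ set
\[\|Z\|_*=\|Z\|_{L^\infty(B_j)}+r_j^{1-1/p}\|\nabla Z\|_{L^{2p}(B_j)}.\]
H\"older's and Young's inequalities give $\|\mathcal G_jZ\|_*\le Cr_j^{2-2/p}\|Z\|_{L^p(B_j)}$. They use only the absolute values of the kernel and of its gradient, so $C$ does not depend on $N$. By \eqref{radius}, the map $Z\mapsto\mathcal G_j(\mathcal VZ-\dd\cdot\nabla Z)$ has norm at most $C(\delta+r_j^{1-1/p}\|\dd\|_{2p})$ for $\|\cdot\|_*$. This is less than $1/2$ for large $M$. The image of $I$ has norm at most $C\delta$. The equation $Z_j=I+\mathcal G_j(\mathcal VZ_j-\dd\cdot\nabla Z_j)$ therefore has a solution $Z_j\in W^{2,p}(B_j)$, and
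\[PZ_j=\mathcal VZ_j,\qquad\|Z_j-I\|_*\le C\delta .\]

\paragraph{Gluing.} Let $Z=\sum_j\zeta_jZ_j$ and $b_0=\sum_j\1_{B_j}(|\nabla Z_j|+\delta/r_j)$. For large $M$ we have $|Z-I|\le1/2$. Since $\sum_j\zeta_j=1$, we also have $|\nabla Z|\le Cb_0$ and
\[|PZ-\mathcal VZ|=\Big|\sum_j\big(2\nabla\zeta_j\cdot\nabla Z_j+(P\zeta_j)(Z_j-I)\big)\Big|\le C\gamma\,(b_0+|\dd|).\]
The bounded overlap gives
\[\int_Xb_0^{2p}\le C\delta^{2p}\sum_jr_j^{2-2p}\le C\delta^{2p}\int_X\gamma^{2p},\]
so that $\|b_0\|_{2p}^2\le C\delta M$. In two dimensions $W^{2,p}$ is an algebra of continuous functions. Hence $u=Z^{-1}U\in W^{2,p}$, and
\[Z\,Pu+2\nabla Z\cdot\nabla u+(PZ-\mathcal VZ)u=0 .\]
This yields \eqref{red} and \eqref{sizes} with $b=C(b_0+|\dd|)$.

It remains to improve the regularity of $u$. We know that $\nabla u\in L^{2p}$. If $\nabla u\in L^t$ with $t\ge2p$, then \eqref{red}, elliptic regularity and the Sobolev embedding allow us to decrease $1/t$ by any amount smaller than $\frac12-\frac1{2p}$. After finitely many steps $\nabla u$ is bounded, and then $u\in W^{2,2p}$. \qed

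\subsection{Proof of Proposition \ref{logamp}}

Note that $u\in C^1$, since $2p>2$. On the open set $O=\{\nabla u\ne0\}$ define
\[h_2=\log|\nabla u|,\qquad Q=\frac{\sum_i\Delta u_i\,\nabla u_i}{|\nabla u|^2},\qquad\text{where }|\nabla u|^2=\sum_i|\nabla u_i|^2 .\]
The following lemma is a vector form of a classical identity for $\log|\nabla u|$ on surfaces.

\begin{lem}\label{bochner}
Let $\mathcal K$ be the Gauss curvature of $X$. In the sense of distributions on $O$,
\[\dv(\nabla h_2-Q)\ge\mathcal K-\frac{|\Delta u|^2}{2|\nabla u|^2}.\]
\end{lem}

\begin{proof}
By approximation in $W^{2,2p}\subset C^1$ we may assume that $u$ is smooth. In an isothermal coordinate the metric is $e^{2\psi}|dz|^2$. Passing to the Euclidean metric adds $\psi$ to $h_2$ and does not change the one-form dual to $Q$. Since $\mathcal K=-\Delta\psi$, it suffices to treat the Euclidean case.

Let $W=\partial u\in\mathbb C^N$, so that $|W|=|\nabla u|/2$ and $\bar\partial W=\Delta u/4$. Put
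\[\alpha_1=\frac{\sum_i\partial W_i\,\overline{W_i}}{|W|^2},\qquad\alpha_2=\frac{\sum_i\bar\partial W_i\,\overline{W_i}}{|W|^2}=\frac12(Q_1+iQ_2).\]
Then $\partial\log|W|^2=\alpha_1+\overline{\alpha_2}$. Differentiating, and using the Cauchy--Schwarz inequality for $\alpha_1$, we find
\[\bar\partial\alpha_1-\partial\alpha_2=\frac{|\partial W|^2-|\bar\partial W|^2}{|W|^2}-|\alpha_1|^2+|\alpha_2|^2\ge-\frac{|\bar\partial W|^2}{|W|^2}=-\frac{|\Delta u|^2}{4|\nabla u|^2}.\]
The lemma follows, because $\Delta h_2=2\bar\partial\partial\log|W|^2=2(\bar\partial\alpha_1-\partial\alpha_2)+4\,\mathrm{Re}\,\partial\alpha_2$ and $4\,\mathrm{Re}\,\partial\alpha_2=\dv Q$.
\end{proof}

Fix a smooth convex function $\Psi$ with $\Psi=0$ on $(-\infty,0]$ and $\Psi'=1$ on $[1,\infty)$. Let
\[h_1=\log(\gamma|u|),\qquad h=h_1+\Psi(h_2-h_1),\qquad\theta=\Psi'(h_2-h_1),\]
with $h=h_1$ and $\theta=0$ outside $O$. Both $h$ and $\theta$ are in $W^{1,2p}$. Moreover $\max(h_1,h_2)-1\le h\le\max(h_1,h_2)$, which gives the first assertion.

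The function $\theta$ is supported in the compact set $\{|\nabla u|\ge\gamma|u|\}\subset O$. On this set, \eqref{red} gives $|\Delta u|\le2b|\nabla u|$ and $|Q|\le2b$. On the set $\{h_2-h_1\le1\}$, which contains the points where $\theta<1$ or $\Psi''(h_2-h_1)\ne0$, we have $|\nabla h_1|\le(1+e)\gamma$. Put
\[g_0=4\gamma+2b,\qquad Y=(1-\theta)\nabla h_1+\theta Q .\]
Then $|Y|\le g_0$ and $\nabla h-Y=\theta(\nabla h_2-Q)$. Applying Lemma \ref{bochner} to the product of $\theta$ with a nonnegative test function, we get
\[\dv(\nabla h-Y)\ge-C(1+b^2)+\Psi''(h_2-h_1)\,(\nabla h_2-\nabla h_1)\cdot(\nabla h_2-Q).\]
Where $\Psi''(h_2-h_1)\ne0$, both $|\nabla h_1|$ and $|Q|$ are at most $g_0$. If $|\nabla h_2|\ge3g_0$, the last term is nonnegative. Otherwise it is at least $-Cg_0^2$, and $|\nabla h|=|(1-\theta)\nabla h_1+\theta\nabla h_2|\le3g_0$. This is \eqref{ineq}. \qed

\subsection{Proof of Proposition \ref{pot}}

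We assume that $\eta\le(p-1)/9$; one more smallness condition will appear in Step 3. We use the Calder\'on--Zygmund inequality with the usual growth of its constant,
\begin{equation}\label{cz}
\|\nabla^2v\|_1\le\frac{C_X}{t-1}\|\Delta v\|_t,\qquad1<t\le2 .
\end{equation}
It follows by Marcinkiewicz interpolation from the weak type $(1,1)$ of the singular integral $\nabla^2\Delta^{-1}$; see \cite[Chapter II]{stein}.

\paragraph{Step 1. Removal of $Y$.} Let $w$ be the solution of $\Delta w=\dv Y$ with mean zero. Then
\[\|w\|_\infty+\|\nabla w\|_{2p}\le C\|g\|_{2p}\le CM^{1-\eta/2}.\]
It is therefore enough to prove the estimate for the continuous function $H=h-w$. Replace $g$ by $g+|\nabla w|$, which only changes $C_0$. Then
\begin{equation}\label{super}
-\Delta H\le S:=f+g^2\1_{\{|\nabla H|\le g\}},\qquad\|S\|_p\le CM^{1+\eta}.
\end{equation}
Define $r$ by $r^{2-2/p}=M^{-2\eta}$. In Steps 2 and 3 we prove that for every $x\in X$,
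\begin{equation}\label{ball}
\max_XH\le\sup_{B(x,2r)}H+CM^{1-\eta/2}.
\end{equation}
Adding a constant to $H$, we assume that $\sup_{B(x,2r)}H=-1$.

\paragraph{Step 2. An obstacle problem.} Let $a=r^{-2}\1_{B(x,r)}$. The form $\mathcal E(v,v')=\int_X(\nabla v\cdot\nabla v'+avv')$ is coercive on $H^1(X)$. Let $v$ minimize $\mathcal E(v,v)$ among the functions $v\ge H$, and put $\mu=-\Delta v+av$. Then $\mu\ge0$, and hence $v\ge0$.

We claim that $\mu\le S$. This is the Lewy--Stampacchia inequality \cite{ls}, whose proof is short. Let $v'$ minimize $\frac12\mathcal E(v',v')-\int Sv'$ among the functions $v'\le v$, so that $-\Delta v'+av'\le S$. Put $\psi=(H-v')_+$. The function $v'+\psi$ is a competitor for $v'$, and $aH\le0$. Together with \eqref{super}, this gives
\[\mathcal E(v',\psi)\ge\int_XS\psi\ge\mathcal E(H,\psi).\]
Thus $\mathcal E(\psi,\psi)\le0$, that is, $v'\ge H$. Each of $v$ and $v'$ is now a competitor for the other, so $\mathcal E(v,v'-v)\ge0$ and $\mathcal E(v',v-v')\ge\int S(v-v')\ge0$. Adding these inequalities gives $v=v'$, which proves the claim.

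In particular $v\in W^{2,p}$ is continuous. The function $\mu$ vanishes on the open set $\{v>H\}$, which contains $B(x,2r)$. Almost everywhere on $\{v=H\}$ we have $\nabla v=\nabla H$. Therefore
\begin{equation}\label{mu}
0\le\mu\le f+g^2\1_{\{|\nabla v|\le g\}},\qquad\mu=0\text{ on }B(x,2r).
\end{equation}

Let $m=\int_X\mu=\int_Xav$. Let $\mathcal G$ be the Green operator of $-\Delta$ on $X$, with a constant added to its kernel so that the kernel lies between $0$ and $C(1+|\log\dist|)$. We have $v=\mathcal G\mu-\mathcal G(av)+c_0$ for some constant $c_0$. The mean of $v$ on $B(x,r)$ is at most $Cm$, and that of $\mathcal G(av)$ is at most $Cm\log(1/r)$. Hence $c_0\le Cm\log M$. Bound $\mathcal G\mu$ by $C\|\mu\|_t$ with $\frac1t=\frac34+\frac1{4p}$, and interpolate between $L^1$ and $L^p$. We obtain
\begin{equation}\label{supv}
\max_Xv\le Cm^{3/4}M^{(1+\eta)/4}+Cm\log M .
\end{equation}
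By \eqref{super}, $m\le CM^{1+\eta}$. Also $\|a\|_p\le CM^{2\eta}$. For large $M$ it follows that
\begin{equation}\label{lap}
\|\Delta v\|_1\le2m,\qquad\|\Delta v\|_p\le M^{1+4\eta}.
\end{equation}

\paragraph{Step 3. The mass.} We show that $m\le CM^{1-\eta}$. We may suppose that $m\ge M^{1-\eta}$. Let $\vartheta=1/(\eta\log M)$, which is less than $1$ for large $M$, and define $t$ by $1/t=1-\vartheta+\vartheta/p$. By \eqref{lap},
\[\|\Delta v\|_t\le2m\,(M^{5\eta})^\vartheta=2e^5m,\qquad t-1\ge\vartheta(1-1/p).\]
Thus \eqref{cz} gives
\begin{equation}\label{hess}
\|\nabla^2v\|_1\le C_1\,\eta\,m\log M,
\end{equation}
where $C_1$ depends only on $X$ and $p$.

Choose a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,M^{2/3}]$, $\chi=1$ on $[M^{5/6},\infty)$ and $\xi\chi'(\xi)\le12/\log M$ for all $\xi$. We split $m$ according to the size of $|\nabla v|$. By \eqref{mu},
\[\int_X\chi(|\nabla v|)\mu\le\|f\|_1+\int_{\{g\ge M^{2/3}\}}g^2\le CM^{1-\eta}+CM^{(1+\eta)p-4(p-1)/3}\le CM^{1-\eta},\]
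where we used $\eta(p+1)\le(p-1)/3$.

For the other part, take a smooth function $0\le\zeta\le1$ which vanishes on $B(x,r)$, equals $1$ outside $B(x,2r)$, and satisfies $\|\nabla\zeta\|_1\le C$. Then $\mu=-\zeta\Delta v$. The vector field $\zeta(1-\chi(|\nabla v|))\nabla v$ is in $W^{1,p}$, so its divergence has integral zero. With \eqref{hess}, this gives
\begin{align*}
\int_X\big(1-\chi(|\nabla v|)\big)\mu&=\int_X\big(1-\chi(|\nabla v|)\big)\nabla\zeta\cdot\nabla v-\int_X\zeta\,\chi'(|\nabla v|)\,\nabla|\nabla v|\cdot\nabla v\\
&\le CM^{5/6}+12\,C_1\eta\,m .
\end{align*}
We fix $\eta$ so that $12\,C_1\eta\le1/2$. Adding the two parts gives $m\le CM^{1-\eta}$. By \eqref{supv}, $H\le v\le CM^{1-\eta/2}$, and \eqref{ball} is proved.

\paragraph{Step 4. Averaging.} The nonnegative function $H_*=\max_XH-H$ satisfies $\Delta H_*\le S$. We apply the weak Harnack inequality \cite[Theorem 8.18]{gt} in an isothermal coordinate, and then use \eqref{super} and \eqref{ball}:
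\[r^{-2}\int_{B(x,2r)}H_*\le C\Big(\inf_{B(x,2r)}H_*+r^{2-2/p}\|S\|_p\Big)\le CM^{1-\eta/2}.\]
Integration with respect to $x$ completes the proof. \qed

\subsection{Proof of Theorem \ref{ucp}}\label{pucp}

We may assume that $U\not\equiv0$ and, after increasing $M$, that $M$ is large. Take $\eta$ from Proposition \ref{pot}, put $\sigma=1-\eta/2$, and let $u,\gamma,b$ be given by Proposition \ref{mult}. Multiply $U$ and $u$ by a constant so that $\max_X(\gamma|u|+|\nabla u|)=1$. Then $\max_X|U|\le2$.

For $\epsilon'>0$ the function $(u,\epsilon')$, with values in $\R^{N+1}$, vanishes nowhere and satisfies \eqref{red}. We apply Propositions \ref{logamp} and \ref{pot} to it and let $\epsilon'\to0$. By monotone convergence,
\[\int_X\log\frac1{\gamma|u|+|\nabla u|}\le CM^\sigma .\]
Let $R=C'M^\sigma$, with $C'$ large depending on $\epsilon$. By Chebyshev's inequality and \eqref{sizes}, outside a set of area $\epsilon/2$ we have $\gamma|u|+|\nabla u|\ge2e^{-R}$ and $\gamma\le e^R$. At each such point, either $|u|\ge e^{-2R}$ or the point belongs to $\Sigma=\{|\nabla u|\ge e^{-R}\}$.

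It remains to show that $u$ is rarely small on $\Sigma$. Let $\alpha=1-1/p$. For every unit vector $\xi\in\R^N$ we have $|u\cdot\xi|\le1$ and $|\Delta(u\cdot\xi)|\le b$. Hence
\[\|u\cdot\xi\|_{C^{1,\alpha}}\le C(1+\|b\|_{2p})\le e^R .\]
Given $x\in\Sigma$, choose $\xi$ such that $|\nabla(u\cdot\xi)(x)|\ge e^{-R}/2$. Put $\ell=e^{-3R/\alpha}$. In a coordinate chart, the derivative of $u\cdot\xi$ in some fixed direction is at least $e^{-R}/C$ throughout $B(x,\ell)$. By Fubini's theorem, the set $\{|u|<\ell e^{-2R}\}$ occupies at most a fraction $Ce^{-R}$ of this ball. We cover $\Sigma$ by such balls with bounded overlap, and find that $\Sigma\cap\{|u|<\ell e^{-2R}\}$ has area at most $Ce^{-R}\le\epsilon/2$. Therefore $|U|\ge\frac14\ell e^{-2R}\max_X|U|$ outside a set of area at most $\epsilon$. \qed

\subsection{Proof of Propositions \ref{low} and \ref{spec}}

Let $\phi\in E_\lambda$ with $\|\phi\|=1$, and let $U$ be as in \eqref{coupled}. Since $\rho$ is integrable, $\max_X|U|\ge1/C$. For the same reason there is $\epsilon>0$ such that $\int_E\rho\le\frac12\int_\omega c$ whenever $E\subset X$ has area at most $\epsilon$. Theorem \ref{ucp}, with $M=C\lambda$, gives
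\[\sum_{n\ge0}\|\phi_n\|_\omega^2=\int_{\Phi^{-1}(\omega)}|U|^2\rho\ge e^{-C\lambda^\sigma}.\]
Let $n_0=\lceil C'\lambda^\sigma\rceil$ with $C'$ large. If $\|\phi_n\|_\omega<2^{-n_0}$ for all $n\le n_0$, then by \eqref{seq} the sum is at most $(n_0+2)4^{-n_0}$, which is impossible. Thus
\begin{equation}\label{onen}
\|\phi_n\|_\omega\ge2^{-n_0}\quad\text{for some }n\le n_0 .
\end{equation}

For this $n$, consider the entire function
\[\varphi(\zeta)=\|\phi_n\|_\omega^{-1}\int_\omega(e^{\zeta L/\lambda}\phi)\,\phi_n\,c\,dx .\]
Both $|\varphi(\zeta)|$ and $|\varphi'(\zeta)|$ are at most $e^{|\zeta|}$, and $\varphi^{(n)}(0)=2^n\|\phi_n\|_\omega\ge2^{-n_0}$. Since $n_0^n\ge n!$, Cauchy's inequality gives $\max_{|\zeta|\le n_0}|\varphi|\ge2^{-n_0}$. We apply the two-constants theorem in the disc $\{|\zeta|<4n_0\}$ slit along $[0,n_0]$. By scaling, there is an absolute constant $\theta\in(0,1)$ such that
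\[2^{-n_0}\le\Big(\max_{[0,n_0]}|\varphi|\Big)^\theta e^{4n_0(1-\theta)}.\]
Together with the bound on $\varphi'$, this yields
\[e^{-Cn_0}\le\int_0^{n_0}|\varphi(\zeta)|^2d\zeta\le\lambda\int_0^{n_0/\lambda}\|e^{tL}\phi\|_\omega^2\,dt .\]
Proposition \ref{low} follows.

Suppose now that $A=I$ and $c=1$. Choose a disc $B$ with $\overline{8B}\subset\Omega$ and $|B\cap\omega|>0$. The function $\cosh(t\sqrt L)\phi$ is harmonic in $\Omega\times(-1,1)$, and its $L^2$ norm there is at most $2e^{\sqrt\lambda}$. Hence $\phi$ extends holomorphically to a fixed complex neighbourhood of $4B$, where it is bounded by $\Lambda=Ce^{\sqrt\lambda}$.

For functions with such an extension, propagation of smallness from sets of positive measure \cite{ape} states that $\sup_{2B}|\phi|\le C\Lambda^{1-\theta}\|\phi\|_{L^1(B\cap\omega)}^\theta$, with $C$ and $\theta\in(0,1)$ independent of $\phi$. The two-constants theorem, applied in each variable, extends this bound to a complex neighbourhood of $\overline B$, with a smaller $\theta$. Cauchy's inequalities then give
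\[\|\phi_n\|_B\le\big(C(n+1)\big)^{2n+1}e^{\sqrt\lambda}\,\|\phi\|_\omega^\theta,\qquad n\ge0 .\]
We compare this with \eqref{onen}, written for $B$ in place of $\omega$. Since $\sigma>1/2$, we get $\|\phi\|_\omega\ge e^{-C\lambda^\sigma\log\lambda}$. \qed

\subsection{Proof of Theorem \ref{main}}

Let $\beta=\sigma/(1-\sigma)$, $C_2=C_*+1$ and $C_3=2^{\beta+1}C_2$. For $0<\tau\le1$ put $\lambda=(C_3/\tau)^{1/(1-\sigma)}$, so that
\[\lambda\ge1,\qquad\lambda\tau=C_3\lambda^\sigma,\qquad\lambda^\sigma=(C_3/\tau)^\beta,\qquad\tau/2\ge C_*\lambda^{\sigma-1}.\]
Write $y(t)=e^{-tL}y_0=y_1(t)+y_2(t)$, where $y_1$ is the orthogonal projection of $y$ on $E_\lambda$. For $t\ge\tau/2$ we have $\|y_2(t)\|^2\le e^{-\lambda\tau}\|y_0\|^2$. Proposition \ref{low}, applied to $\phi=y_1(\tau)$, gives
\[\|y_1(\tau)\|^2\le e^{C_*\lambda^\sigma}\int_{\tau/2}^\tau\|y_1(t)\|_\omega^2\,dt .\]
Consequently,
\[\|y(\tau)\|^2\le e^{C_2\lambda^\sigma}\Big(\int_0^\tau\|y(t)\|_\omega^2\,dt+e^{-C_3\lambda^\sigma}\|y_0\|^2\Big).\]
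Let $\psi(\tau)=\exp(-C_2(C_3/\tau)^\beta)$. Since $C_3\ge2^\beta C_2$, we have shown that
\[\psi(\tau)\|y(\tau)\|^2-\psi(\tau/2)\|y(0)\|^2\le\int_0^\tau\|y(t)\|_\omega^2\,dt .\]
We apply this inequality to $y(\tau+\cdot)$ with $\tau=2^{-j}T$, and sum over $j\ge1$. The left-hand sides telescope, and we obtain
\[\psi(T/2)\|y(T)\|^2\le\int_0^T\|y(t)\|_\omega^2\,dt .\]
This is the stated bound for $K(T)$. The exponent $\sigma$, and hence $\beta$, does not depend on $\omega$. For $T>1$ one uses the control for time $1$ and extends it by zero. \qed

\subsection{Proof of Theorem \ref{lower}}

The example realizes an operator of Grushin type \cite{bcg} as a uniformly elliptic one, by placing its singular set on a snowflake curve. Let $\nu=1-1/\beta\in(0,1)$ and $\alpha=1-\nu/2\in(1/2,1)$. We write $\asymp$ for equality up to constant factors.

The closed von Koch curve $\Gamma$ with similarity ratio $4^{-\alpha}$ has a positively oriented parametrization $\Phi$ by the unit circle with $|\Phi(z)-\Phi(z')|\asymp|z-z'|^\alpha$. This map is quasisymmetric, and $\Gamma$ is a quasicircle. We extend $\Phi$ in the manner of Tukia \cite{tukia}. On each side of the circle, $\Phi$ is the composition of a quasisymmetric homeomorphism of the circle with the boundary values of a Riemann map. Replace this homeomorphism by its Douady--Earle extension, which is a real-analytic diffeomorphism and is bi-Lipschitz for the hyperbolic metric \cite{de}. We obtain a quasiconformal map $\Phi$ of the sphere, bi-Lipschitz for the hyperbolic metrics on each side of the circle.

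Let $D$ be a disc centred at $0$, of radius slightly larger than $1$, on whose closure $\Phi$ is finite. By Koebe's distortion theorem and quasisymmetry,
\[J(z)\asymp\frac{\dist(\Phi(z),\Gamma)^2}{\big||z|-1\big|^2}\asymp\rho(z):=\big||z|-1\big|^{-\nu},\qquad z\in D,\ |z|\ne1 .\]
Define
\[\Omega=\Phi(D),\qquad\omega=\Phi(\{|z|<1/4\}),\qquad A\circ\Phi=D\Phi\,D\Phi^T/J,\qquad c\circ\Phi=\rho/J .\]
The domain $\Omega$ is smooth, and Assumption \ref{a2} holds with $\det A=1$. As in \eqref{forms}, $L$ is unitarily equivalent to $-\rho^{-1}\Delta$ in $L^2(D,\rho\,dx)$.

This operator commutes with rotations. Let $\psi_n(r)\cos n\theta$, with $\psi_n\ge0$, be its normalized lowest eigenfunction of angular order $n$, and let $\Lambda_n$ be the eigenvalue. A test function with radial profile $\chi(n(r-1))$, where $\chi$ is a fixed bump function, has energy $\asymp n$ and squared norm $\asymp n^{\nu-1}$. Hence $\Lambda_n\le Cn^{2-\nu}$ for large $n$. In the variable $t=\log r$ we then have
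\[\partial_t^2\psi_n=(n^2-\Lambda_nr^2\rho)\psi_n\ge\frac{n^2}4\psi_n\qquad\text{for }r\le1/2 .\]
The function $e^{nt/2}(\partial_t\psi_n-\frac n2\psi_n)$ is thus nondecreasing in this range, and it tends to $0$ as $t\to-\infty$. So $r^{-n/2}\psi_n$ is nondecreasing on $(0,1/2]$, and $\psi_n(r)\le2^{-n/2}\psi_n(2r)$ for $r\le1/4$. The corresponding eigenfunction of $L$ therefore has norm at most $C2^{-n/2}$ on $\omega$. Inserting it in \eqref{obs}, we get for $T\le1$
\[\log K(T)\ge\frac{\log2}2\,n-Cn^{2-\nu}T-C .\]
We choose $n=\lfloor\epsilon T^{-1/(1-\nu)}\rfloor$ with $\epsilon>0$ small. Since $1/(1-\nu)=\beta$, the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{ae} {\sc G. Alessandrini and L. Escauriaza}, {\em Null-controllability of one-dimensional parabolic equations}, ESAIM Control Optim. Calc. Var., 14 (2008), pp. 284--293.

\bibitem{ape} {\sc J. Apraiz and L. Escauriaza}, {\em Null-control and measurable sets}, ESAIM Control Optim. Calc. Var., 19 (2013), pp. 239--254.

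\bibitem{aewz} {\sc J. Apraiz, L. Escauriaza, G. Wang, and C. Zhang}, {\em Observability inequalities and measurable sets}, J. Eur. Math. Soc., 16 (2014), pp. 2433--2475.

\bibitem{aim} {\sc K. Astala, T. Iwaniec, and G. Martin}, {\em Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{ak} {\sc K. Astala and P. Koskela}, {\em Quasiconformal mappings and global integrability of the derivative}, J. Anal. Math., 57 (1991), pp. 203--220.

\bibitem{bcg} {\sc K. Beauchard, P. Cannarsa, and R. Guglielmi}, {\em Null controllability of Grushin-type operators in dimension two}, J. Eur. Math. Soc., 16 (2014), pp. 67--101.

\bibitem{bm} {\sc N. Burq and I. Moyano}, {\em Propagation of smallness and control for heat equations}, J. Eur. Math. Soc., 25 (2023), pp. 1349--1377.

\bibitem{dz} {\sc B. Davey and J. Zhu}, {\em Quantitative uniqueness of solutions to second order elliptic equations with singular potentials in two dimensions}, Calc. Var. Partial Differential Equations, 57 (2018), article 92.

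\bibitem{de} {\sc A. Douady and C. J. Earle}, {\em Conformally natural extension of homeomorphisms of the circle}, Acta Math., 157 (1986), pp. 23--48.

\bibitem{dop} {\sc A. Doubova, A. Osses, and J.-P. Puel}, {\em Exact controllability to trajectories for semilinear heat equations with discontinuous diffusion coefficients}, ESAIM Control Optim. Calc. Var., 8 (2002), pp. 621--661.

\bibitem{fcz} {\sc E. Fern\'andez-Cara and E. Zuazua}, {\em On the null controllability of the one-dimensional heat equation with BV coefficients}, Comput. Appl. Math., 21 (2002), pp. 167--190.

\bibitem{filonov} {\sc N. Filonov}, {\em Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci., 106 (2001), pp. 3078--3086.

\bibitem{fi} {\sc A. V. Fursikov and O. Yu. Imanuvilov}, {\em Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

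\bibitem{go} {\sc F. W. Gehring and B. G. Osgood}, {\em Uniform domains and the quasi-hyperbolic metric}, J. Anal. Math., 36 (1979), pp. 50--74.

\bibitem{gt} {\sc D. Gilbarg and N. S. Trudinger}, {\em Elliptic partial differential equations of second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{gomez} {\sc C. Gomez}, {\em Wave propagation in underwater acoustic waveguides with rough boundaries}, arXiv:1110.3846.

\bibitem{is} {\sc C. Imbert and L. Silvestre}, {\em Estimates on elliptic equations that hold only where the gradient is large}, J. Eur. Math. Soc., 18 (2016), pp. 1321--1338.

\bibitem{ksw} {\sc C. Kenig, L. Silvestre, and J.-N. Wang}, {\em On Landis' conjecture in the plane}, Comm. Partial Differential Equations, 40 (2015), pp. 766--789.

\bibitem{lr} {\sc G. Lebeau and L. Robbiano}, {\em Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations, 20 (1995), pp. 335--356.

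\bibitem{lrr} {\sc J. Le Rousseau and L. Robbiano}, {\em Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces}, Invent. Math., 183 (2011), pp. 245--336.

\bibitem{ls} {\sc H. Lewy and G. Stampacchia}, {\em On the smoothness of superharmonics which solve a minimum problem}, J. Anal. Math., 23 (1970), pp. 227--236.

\bibitem{lmnn} {\sc A. Logunov, E. Malinnikova, N. Nadirashvili, and F. Nazarov}, {\em The Landis conjecture on exponential decay}, arXiv:2007.07034.

\bibitem{meshkov} {\sc V. Z. Meshkov}, {\em On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR Sb., 72 (1992), pp. 343--361.

\bibitem{miller} {\sc L. Miller}, {\em A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups}, Discrete Contin. Dyn. Syst. Ser. B, 14 (2010), pp. 1465--1485.

\bibitem{ss} {\sc E. Shargorodsky and A. V. Sobolev}, {\em Quasiconformal mappings and periodic spectral problems in dimension two}, J. Anal. Math., 91 (2003), pp. 67--103.

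\bibitem{shen} {\sc Z. Shen}, {\em $L^p$ estimates for Schr\"odinger operators with certain potentials}, Ann. Inst. Fourier, 45 (1995), pp. 513--546.

\bibitem{smst} {\sc W. Smith and D. A. Stegenga}, {\em Exponential integrability of the quasi-hyperbolic metric on H\"older domains}, Ann. Acad. Sci. Fenn. Ser. A I Math., 16 (1991), pp. 345--360.

\bibitem{stein} {\sc E. M. Stein}, {\em Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{tukia} {\sc P. Tukia}, {\em Extension of quasisymmetric and Lipschitz embeddings of the real line into the plane}, Ann. Acad. Sci. Fenn. Ser. A I Math., 6 (1981), pp. 89--94.

\bibitem{zuazua} {\sc E. Zuazua}, {\em Controllability and observability of partial differential equations: some results and open problems}, in Handbook of Differential Equations: Evolutionary Equations, vol. 3, Elsevier, 2007, pp. 527--621.

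\end{thebibliography}
\end{document}
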